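\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\setlist[enumerate,1]{label={(\alph*)}}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Sym}{Sym}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\f}{\mathfrak{f}}

\newtheorem{tm}{Theorem}[section]
\newtheorem{pr}[tm]{Proposition}
\newtheorem{lm}[tm]{Lemma}
\newtheorem{cy}[tm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[tm]{Definition}

\title{Unobstructedness of SYZ fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the smooth fibers of a Maslov zero Lagrangian torus fibration over a polarized tropical sphere of dimension at least three are unobstructed. No assumption is made on the singular fibers, and the discriminant may have codimension one. In fact, the fibration need only exist over a neighborhood of a finite graph. Parallel results hold for exact symplectic manifolds, and for special Lagrangian fibrations whose base is singular in codimension two and carries no parallel bivector. It follows that the Fukaya algebra of each fiber is formal, and that the family Floer mirror is smooth of the expected dimension.
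\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{A consequence of concavity}\label{sec:conc}
Let $\Lambda$ be the Novikov field with parameter $T$ and valuation $\val$. Let $f=\sum_{k\in\Z}a_ky^k$ be a non-zero Laurent series converging on $\Lambda^\times$. The function
\[
v\longmapsto\min_k\,(\val(a_k)+kv)
\]
is concave on $\R$. If $f$ descends to the Tate curve $\Lambda^\times/T^\Z$, this function is periodic, and so it is constant. Therefore $a_0\neq0$. Applying this observation to $f-a_0$, we recover the fact that analytic functions on the Tate curve are constant.

Lagrangian Floer theory produces series of the same kind. Let $L$ be a Lagrangian torus of Maslov index zero in a symplectic manifold $(M,\omega)$. Counts of holomorphic disks give classes $\m_{0,\beta}\in H^2(L;\R)$ indexed by $\beta\in H_2(M,L;\Z)$. They form the obstruction series
\begin{equation}\label{eq:Q}
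Q(y)=\sum_\beta \m_{0,\beta}\,T^{\omega(\beta)}y^{\partial\beta},\qquad y\in H^1(L;\Lambda^\times).
\end{equation}
This series converges when $\val(y)$ is small. That is a theorem of Fukaya~\cite{Fu}, and it is also a consequence of the reverse isoperimetric inequality of Groman and Solomon~\cite{GS}.

The main reason for wanting convergence is the proposal of Strominger, Yau and Zaslow~\cite{SYZ}, according to which the mirror of $M$ is the space of fibers of a Lagrangian torus fibration equipped with local systems. However, a local system $y$ defines an object of the Fukaya category only if $Q(y)=0$. For the mirror to have the right dimension, $Q$ must vanish identically. We prove that it does for the bases described below.

\subsection{The polyhedral case}
Throughout, $(M,\omega)$ is a symplectic manifold of dimension $2n$ that is either closed or of bounded geometry in the sense of~\cite{GS}. By an \textbf{SYZ bundle} in $M$ we mean a smooth fiber bundle
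\[
\pi:W\to U,
\]
where $W\subset M$ is open, $U$ is a connected oriented $n$-manifold, and each fiber $F_u$ is a Lagrangian torus whose Maslov class vanishes on $H_2(M,F_u;\Z)$. We assume nothing about $M\setminus W$. Flux gives $U$ an integral affine structure, along with flat identifications
\[
H^1(F_u;\R)=T_uU,\qquad H^2(F_u;\R)=\textstyle\bigwedge^2T_uU.
\]
We call a Maslov zero torus \textbf{strongly unobstructed} if $\m_{0,\beta}=0$ for all $\beta$. By Lemma~\ref{lm:inv}, this condition is independent of all choices.

A \textbf{polyhedral affine manifold} is a connected oriented topological $n$-manifold $B$ without boundary, together with the following data.
\begin{enumerate}
\item A decomposition of $B$ into finitely many embedded cells, glued along faces by integral affine maps. Each cell is a convex polyhedron, possibly unbounded, with rational facet normals and at least one vertex.
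\item For each vertex $v$, a chart centered at $v$ whose restriction to each maximal cell is the restriction of an integral affine isomorphism.
\end{enumerate}
Take the vertex charts to have disjoint domains. Together with the interiors of the maximal cells, they define an integral affine structure on an open set $B_0\subset B$. The tropical manifolds of Gross and Siebert~\cite{GSi}, when oriented and without boundary, are of this form. A \textbf{polarization} of $B$ is a strictly convex multivalued piecewise linear function. See Definition~\ref{df:pol}.

\begin{tm}\label{tm:cpt}
Let $B$ be a compact polyhedral affine manifold of dimension $n\geq3$ with $H^2(B;\R)=0$. If $n>3$, assume $B$ is polarized. There is a finite union of segments $K\subset B_0$ such that every SYZ bundle whose base is a neighborhood of $K$ in $B_0$, as an integral affine manifold, has strongly unobstructed fibers.
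\end{tm}

The base expected for a Calabi-Yau manifold of holonomy $SU(n)$ is a polarized sphere, and so is covered by the theorem. Only the part of the fibration near $K$ is used. In particular, the discriminant may be any closed subset of the $(n-1)$-skeleton that misses the vertices. This freedom matters, since discriminants of codimension one occur in the constructions of~\cite{Ru,CBM} and are expected to be typical~\cite{Jo}.

For exact manifolds, such as affine log Calabi-Yau varieties, no condition on $B$ is needed.

\begin{tm}\label{tm:exact}
Suppose $\omega$ is exact, and let $B$ be any polyhedral affine manifold. There is a finite union of segments and rays $K\subset B_0$ for which the conclusion of Theorem~\ref{tm:cpt} holds.
\end{tm}

For $n\leq2$, unobstructedness follows from a dimension count. In higher dimensions it is a hypothesis in Tu's construction of the mirror~\cite{Tu}, while Abouzaid~\cite{Ab} imposes a topological condition that excludes disks. Solomon~\cite{So} proved it for tori on which an anti-symplectic involution of $M$ acts by inversion. Such involutions are constructed in~\cite{CBMS} for fibrations with a section and prescribed singular fibers. Holomorphic Lagrangians in hyperk\"ahler manifolds are treated in~\cite{SV}. Yuan~\cite{Y2} showed that if one fiber is unobstructed, then all of them are.

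The closest earlier work is that of Shelukhin, Tonkonog and Vianna~\cite{STV}. They proved that the least area of a disk contributing to the Maurer-Cartan equation is a concave function on the base, and they proposed to use this to show that SYZ fibers are unobstructed. An early version of their paper announced such a statement under an additional assumption. The current version leaves it to future work. The use of concavity is thus their idea. What we add is a maximum principle that never approaches the singular fibers, and a proof that the base satisfies its hypotheses.

\subsection{The special Lagrangian case}
A Riemannian metric $g$ on an integral affine manifold is \textbf{Hessian} if, in integral affine coordinates, it is locally the Hessian of a function. Such a metric defines a measure $\mu=\det(g_{ij})\,dx$.

\begin{tm}\label{tm:hess}
Let $\pi:W\to U$ be an SYZ bundle, and let $g$ be a Hessian metric on $U$ whose metric completion $U\sqcup\Delta$ is compact. Suppose that
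\begin{equation}\label{eq:codim}
\mu\{u\in U\mid d(u,\Delta)<r\}\leq Cr^2
\end{equation}
for some $C$ and all small $r$, and that $\bigwedge^2TU$ has no non-zero parallel section. Then the fibers of $\pi$ are strongly unobstructed.
\end{tm}

Here and below, parallel refers to the flat connection of the affine structure. When the fibers are special Lagrangian in a Calabi-Yau manifold, their Maslov class vanishes and the McLean metric on $U$ is Hessian~\cite{Hi}. When $g$ is a Monge-Amp\`ere metric, as in the picture of Kontsevich and Soibelman~\cite{KS}, the measure $\mu$ is a multiple of the Riemannian volume. Then~\eqref{eq:codim} says that $\Delta$ has finite Minkowski content in codimension two. The absence of parallel bivectors is the affine counterpart of the vanishing of $H^0(Y,\bigwedge^2TY)$ for a mirror $Y$ of holonomy $SU(n)$ with $n\geq3$.

\subsection{The general case}
Theorems~\ref{tm:cpt} and~\ref{tm:exact} come from a statement about tropical curves.

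\begin{df}\label{df:bal}
Let $\Gamma$ be a finite directed graph. Each edge is either a copy of $[0,1]$ joining two vertices, or a copy of $[0,\infty)$ starting at a vertex. A \textbf{balanced graph} in an affine manifold $U$ is a continuous map $h:\Gamma\to U$, affine on each edge, such that the following hold.
\begin{enumerate}
\item\label{it:conn} Any vertex can be reached from any other by a directed path.
\item\label{it:bal} At each vertex, the velocities $v_e$ of the outgoing edges satisfy a relation $\sum a_ev_e=0$ with all $a_e>0$.
\end{enumerate}
It is \textbf{spanning} if no proper parallel subbundle of $h^*TU$ contains the velocities of all the edges.
\end{df}

A connected tropical curve with finitely many edges becomes a balanced graph when each bounded edge is replaced by a pair of opposite ones.

\begin{tm}\label{tm:gen}
Let $\pi:W\to U$ be an SYZ bundle and let $h:\Gamma\to U$ be a spanning balanced graph. Assume one of the following.
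\begin{enumerate}
\item\label{it:A} The flat bundle $h^*\bigwedge^2TU$ has no non-zero parallel section.
\item\label{it:B} The form $\omega$ is exact.
\end{enumerate}
Then the fibers of $\pi$ are strongly unobstructed.
\end{tm}

We do not treat arbitrary bases. Nor do we treat the case when $M$ is closed and the base has a parallel bivector, as happens for hyperk\"ahler manifolds. In that case, given a spanning balanced graph, our argument shows only that the lowest order term of $Q$ along the graph is independent of $y$.

\subsection{Two examples}
Let $\Xi\subset\R^{n+1}$ be a reflexive polytope and let $B=\partial\Xi$. As the chart at a vertex $v$, take the projection to $\R^{n+1}/\R v$. The faces of the polar polytope give a polarization. This is the base associated with the Calabi-Yau hypersurfaces defined by $\Xi$, see~\cite{Gr}. Theorem~\ref{tm:cpt} applies to it for all $n\geq3$, whatever the symplectic manifold in which the bundle sits.

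The second example shows that a topologically small discriminant does not by itself yield a maximum principle. Let $A\in SL_2(\Z)$ have trace greater than $2$, and let $x,y$ be linear coordinates diagonalizing $A$. The quotient $U=\{x,y>0\}/A^\Z$ is homeomorphic to a punctured plane. The function $\sqrt{xy}$ on $U$ is positive and concave, and it tends to zero at the puncture. The first step in the proof of Theorem~\ref{tm:gen} shows that such a function is constant on any balanced graph. Its level sets contain no segments, so every balanced graph in $U$ is a constant map.

\subsection{Application to formality}
Let $\Lambda_0\subset\Lambda$ be the valuation ring and let $\Lambda_+$ be its maximal ideal. The following corollary gives the formality statement of~\cite{So} for SYZ fibers without using an involution.

\begin{cy}\label{cy:formal}
Under the hypotheses of any of the preceding theorems, let $L$ be Lagrangian isotopic to a fiber. Then the minimal model of the Fukaya algebra of $L$ is $A_\infty$-isomorphic to $H^*(L;\Lambda_0)$ with the cup product. In particular, every $b\in H^1(L;\Lambda_+)$ is a bounding cochain, and
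\[
HF^*((L,b),(L,b);\Lambda)\simeq H^*(L;\Lambda).
\]
\end{cy}

\subsection{Application to the mirror}
The family Floer mirror of an SYZ bundle~\cite{Fu,Tu,Y1} is glued from charts indexed by small rational polytopes $P\subset U$. The chart over $P$ is the zero locus of the series~\eqref{eq:Q} in the affinoid domain $\{y\mid\val(y)\in P\}$. When $Q=0$, it is the whole domain. So we obtain the following.

\begin{cy}
Under the hypotheses of any of the preceding theorems, the family Floer mirror of $\pi$ is a smooth $n$-dimensional analytic space, and its projection to $U$ is an affinoid torus fibration.
\end{cy}

\subsection{Idea of the proof}
Suppose the fibers are obstructed. Let $E(u)$ be the least area of a class $\beta$ with $\m_{0,\beta}\neq0$ on the fiber $F_u$. The reverse isoperimetric inequality prevents classes of large area from becoming minimal when $u$ moves a little. So, locally, $E$ is the minimum of finitely many affine functions, and their slopes are the boundaries $\partial\beta$ of the minimal classes.

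Consider a vertex of $\Gamma$ at which $E$ is smallest. By concavity, no slope $\partial\beta$ is negative on an outgoing edge. By balancing, they all vanish on these edges. This propagates over $\Gamma$, and since $\Gamma$ spans, we get $\partial\beta=0$. Hence $\beta$ comes from $H_2(M;\Z)$ and is fixed by monodromy. Its coefficient $\m_{0,\beta}$ is then a parallel bivector. On a polarized base, a non-zero parallel bivector produces a cycle and a cocycle of degree $n-2$ with positive pairing, which is impossible when $H^2(B;\R)=0$.

Section~\ref{sec:prelim} states the results from Floer theory that we use. Section~\ref{sec:lead} describes how the lowest order obstruction varies with the fiber, and Section~\ref{sec:proof} proves Theorem~\ref{tm:gen}. Sections~\ref{sec:poly} and~\ref{sec:hess} concern affine geometry alone. The remaining statements of the introduction are deduced in Section~\ref{sec:app}.

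\section{Preliminaries on Fukaya algebras}\label{sec:prelim}
Let $L\subset M$ be an oriented Lagrangian torus of Maslov index zero with a spin structure, and write $H=H^*(L;\R)$. On the fibers of an SYZ bundle we use the orientation coming from $U$ and the spin structure defined by translation invariant frames. Both vary continuously with the fiber.

If $M$ is not compact, all almost complex structures agree outside a compact set with a fixed one of bounded geometry. Stable disks of bounded area with boundary on $L$ then stay in a compact set~\cite{Si}, so their moduli spaces are compact and the theory is the same as for closed $M$.

We call a submonoid $G\subset H_2(M,L;\Z)$ \textbf{discrete} if $\omega$ is positive on $G\setminus\{0\}$ and only finitely many elements of $G$ lie below any given area. For an $\omega$-tame $J$, let $G(J)$ be the monoid generated by the classes of $J$-holomorphic stable disks with boundary on $L$. It is discrete by Gromov compactness.

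The following theorem is due to Fukaya~\cite{Fu}, building on~\cite{FOOO}. See also~\cite{Tu,Y1,Y2}. It is the only place where virtual techniques enter.

\begin{tm}\label{tm:fuk}
An $\omega$-tame $J$, together with auxiliary choices, determines operations
\[
\m_{k,\beta}:H^{\otimes k}\to H,\qquad k\geq0,\quad\beta\in G(J),
\]
of degree $2-k$ satisfying the $A_\infty$ relations. We have $\m_{0,0}=\m_{1,0}=0$, and the operations $\m_{k,0}$ form a minimal model of the de Rham algebra of $L$. Moreover, the following hold.
\begin{enumerate}
\item\label{it:div} \textbf{Divisor axiom.} For $b\in H^1(L;\R)$,
\[
\m_{k,\beta}(b,\ldots,b)=\frac{\langle b,\partial\beta\rangle^k}{k!}\,\m_{0,\beta}.
\]
\item\label{it:inv} \textbf{Invariance.} Let $\m'$ arise from another tame $J'$ and other choices. There is an $A_\infty$ homomorphism from $\m$ to $\m'$ with components $\f_{k,\beta}$ of degree $1-k$, indexed by a discrete monoid containing $G(J)$ and $G(J')$, such that $\f_{0,0}=0$ and $\f_{1,0}=\id$.
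\item\label{it:trick} \textbf{Fukaya's trick.} Let $\phi$ be a compactly supported diffeomorphism of $M$, sufficiently close to the identity, such that $\phi(L)$ is Lagrangian. Then $\phi_*J$ is $\omega$-tame, and for suitable choices the operations of $(\phi(L),\phi_*J)$ are those of $(L,J)$ transported by $\phi$.
\end{enumerate}
\end{tm}

The minimal model of the Fukaya algebra of $L$ is $H\otimes\Lambda_0$ with the operations $\m_k=\sum_\beta T^{\omega(\beta)}\m_{k,\beta}$.

We also use the genus zero case of the reverse isoperimetric inequality~\cite{GS}. See~\cite{Du} for a short proof. It provides a constant $c=c(L,J)$ such that the boundary of every $J$-holomorphic disk on $L$ has length at most $c$ times the area of the disk. For $v\in H^1(L;\R)$, let $|v|$ be the infimum of the $C^0$ norms of the forms representing $v$. Summing over the components of stable disks, we get
\begin{equation}\label{eq:rii}
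|\langle v,\partial\beta\rangle|\leq c\,|v|\,\omega(\beta),\qquad\beta\in G(J).
\end{equation}

\section{The leading obstruction}\label{sec:lead}

\begin{df}
The \textbf{obstruction energy} of $L$ is
\[
E(L)=\min\{\omega(\beta)\mid\m_{0,\beta}\neq0\}\in(0,\infty],
\]
with $E(L)=\infty$ if $L$ is strongly unobstructed. The set of \textbf{leading classes} is
\[
S(L)=\{\beta\mid\m_{0,\beta}\neq0,\ \omega(\beta)=E(L)\}.
\]
For $\beta\in S(L)$ we write $o_\beta(L)=\m_{0,\beta}\in H^2(L;\R)$.
\end{df}

The set $S(L)$ is finite. By the divisor axiom, $E$ is the part of the invariant $\Psi$ of~\cite{STV} that involves inputs of degree one. We will need to follow the classes $o_\beta$ as well as the number $E$.

\begin{lm}\label{lm:inv}
The number $E(L)$, the set $S(L)$ and the classes $o_\beta(L)$ are independent of $J$ and of the auxiliary choices.
\end{lm}

\begin{proof}
Let $\m'$ and $\f$ be as in Theorem~\ref{tm:fuk}\ref{it:inv}, and let $G$ be the discrete monoid appearing there. We work with formal sums $\sum_{\beta\in G}a_\beta q^\beta$. Put
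\[
b=\sum_{\beta\neq0}\f_{0,\beta}\,q^\beta.
\]
The coefficients of $b$ lie in $H^1(L;\R)$. The homomorphism equation with no inputs reads
\[
\sum_{k,\beta}q^\beta\,\m'_{k,\beta}(b,\ldots,b)=\sum_{\alpha,\beta}q^{\alpha+\beta}\,\f_{1,\alpha}(\m_{0,\beta}).
\]
The divisor axiom is a polynomial identity, so it remains valid with these coefficients. Hence
\begin{equation}\label{eq:wall}
\sum_\beta q^\beta e^{\langle b,\partial\beta\rangle}\m'_{0,\beta}
=\sum_\beta q^\beta\Big(\m_{0,\beta}+\sum_{\alpha\neq0}q^\alpha\,\f_{1,\alpha}(\m_{0,\beta})\Big).
\end{equation}
All terms of $e^{\langle b,\partial\beta\rangle}-1$ have positive area. So, the terms of least area on the left of~\eqref{eq:wall} are those of $\sum q^\beta\m'_{0,\beta}$, and the terms of least area on the right are those of $\sum q^\beta\m_{0,\beta}$. In particular, if one of these two sums vanishes, so does the other.
\end{proof}

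The next lemma is a version of the main result of~\cite{Y2}.

\begin{lm}\label{lm:iso}
Strong unobstructedness is preserved by Lagrangian isotopy.
\end{lm}

\begin{proof}
By Theorem~\ref{tm:fuk}\ref{it:trick} and Lemma~\ref{lm:inv}, both the property and its negation hold on open subsets of the parameter interval.
\end{proof}

Now let $\pi:W\to U$ be an SYZ bundle, and abbreviate $E(u)=E(F_u)$, $S(u)=S(F_u)$ and $o_\beta(u)=o_\beta(F_u)$. By Lemma~\ref{lm:iso}, $E$ is either infinite everywhere or finite everywhere. Given $u\in U$ and a small $v\in T_uU=H^1(F_u;\R)$, write $u+v$ for the point with affine coordinate $v$. We identify the homology and cohomology groups attached to $F_u$ and $F_{u+v}$ by parallel transport. By the definition of the affine structure, a class $\beta\in H_2(M,F_u;\Z)$ has area
\begin{equation}\label{eq:flux}
\omega(\beta)+\langle v,\partial\beta\rangle
\end{equation}
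when viewed in $H_2(M,F_{u+v};\Z)$.

\begin{pr}\label{pr:loc}
Suppose $E$ is finite, and let $u\in U$. For all sufficiently small $v$ the following hold.
\begin{enumerate}
\item\label{it:E} $E(u+v)=E(u)+\min_{\beta\in S(u)}\langle v,\partial\beta\rangle$.
\item\label{it:S} $S(u+v)$ consists of those $\beta\in S(u)$ that attain this minimum.
\item\label{it:o} $o_\beta(u+v)=o_\beta(u)$ for $\beta\in S(u+v)$.
\end{enumerate}
In particular, $E$ is continuous, and it is concave along every affine path.
\end{pr}

\begin{proof}
Fix $J$ and auxiliary choices for $F_u$. Translation by $v$ in action-angle coordinates, cut off away from $F_u$, is a diffeomorphism close to the identity that takes $F_u$ to $F_{u+v}$. By Theorem~\ref{tm:fuk}\ref{it:trick} and Lemma~\ref{lm:inv}, we may compute the invariants of $F_{u+v}$ from the classes $\m_{0,\beta}$ of $F_u$, using the areas~\eqref{eq:flux}.

Since $G(J)$ is discrete, there is an $E'>E(u)$ such that $\omega(\beta)\geq E'$ whenever $\m_{0,\beta}\neq0$ and $\beta\notin S(u)$. Take $v$ so small that
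\[
(1+c|v|)E(u)<(1-c|v|)E'.
\]
By inequality~\eqref{eq:rii}, the area~\eqref{eq:flux} is at most the left-hand side for $\beta\in S(u)$, and at least the right-hand side for the other classes with $\m_{0,\beta}\neq0$. So only elements of $S(u)$ can be leading classes of $F_{u+v}$, and all three claims follow.
\end{proof}

\section{Proof of the general theorem}\label{sec:proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{tm:gen}}]
Assume by contradiction that $E$ is finite. We regard $E$, $S$ and $o_\beta$ as defined on $\Gamma$ by composition with $h$.

\emph{Step 1: $E$ is constant on $\Gamma$.}
Let $E_0$ be the least value of $E$ at a vertex, and let $x$ be a vertex with $E(x)=E_0$. Let $e$ be an edge leaving $x$, with velocity $v_e$. If $e$ is bounded, then $E\geq E_0$ at both ends of $e$, and so on all of $e$ by concavity. If $e$ is a ray, then $E|_e$ is positive and concave, hence non-decreasing. So again $E\geq E_0$ on $e$. By Proposition~\ref{pr:loc}\ref{it:E},
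\[
\langle v_e,\partial\beta\rangle\geq0,\qquad\beta\in S(x).
\]
This holds for all edges leaving $x$. Therefore, Definition~\ref{df:bal}\ref{it:bal} gives
\begin{equation}\label{eq:perp}
\langle v_e,\partial\beta\rangle=0,\qquad\beta\in S(x).
\end{equation}
Thus the concave function $E|_e$ has initial slope zero, so $E\leq E_0$ on $e$. It follows that $E=E_0$ on every edge leaving $x$, including at its endpoint. By Definition~\ref{df:bal}\ref{it:conn}, $E=E_0$ on $\Gamma$, and~\eqref{eq:perp} holds at every vertex.

\emph{Step 2: $S$ is locally constant on $\Gamma$.}
Let $x$ be an interior point of an edge $e$. Since $E$ is constant on both sides of $x$, Proposition~\ref{pr:loc}\ref{it:E} shows that~\eqref{eq:perp} holds at $x$ as well. By Proposition~\ref{pr:loc}\ref{it:S}, the set $S$ is constant along $e$, except possibly at the terminal vertex, where it can only grow. So, $|S|$ does not decrease along directed paths. By Definition~\ref{df:bal}\ref{it:conn}, $|S|$ is the same at all vertices. Hence $S$ is constant along each closed edge. By Proposition~\ref{pr:loc}\ref{it:o}, so are the classes $o_\beta$.

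\emph{Step 3: leading classes have trivial boundary.}
By Step 2, the subspaces
\[
\{v\in T_{h(x)}U\mid\langle v,\partial\beta\rangle=0\text{ for all }\beta\in S(x)\},\qquad x\in\Gamma,
\]
form a parallel subbundle of $h^*TU$. By~\eqref{eq:perp}, it contains the velocity of every edge. Since $h$ is spanning, it is all of $h^*TU$. The first homology of a torus is torsion free, so $\partial\beta=0$ for every leading class $\beta$.

Choose $x\in\Gamma$ and $\beta\in S(x)$. By Step 3, $\beta$ is the image of a class $A\in H_2(M;\Z)$, and $\omega(A)=E_0>0$. This contradicts assumption~\ref{it:B}. The image of $A$ in $H_2(M,F_{h(x)};\Z)$ is a parallel section as $x$ ranges over $\Gamma$. By Step 2, it is a leading class everywhere on $\Gamma$, and its coefficient $o_\beta$ is a non-zero parallel section of $h^*\bigwedge^2TU$. This contradicts assumption~\ref{it:A}.
\end{proof}

\section{Polyhedral affine manifolds}\label{sec:poly}
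In this section $B$ is a polyhedral affine manifold. For a cell $\tau$, denote by $T_\tau$ its space of tangent vectors. The chart at a vertex $v$ identifies $T_\sigma$ with $\R^n$ for every maximal cell $\sigma$ containing $v$. A \textbf{constant tensor} on $B$ is a choice of a tensor on $T_\sigma$ for each maximal cell $\sigma$, such that these agree in the chart at every vertex. Since $B$ is connected, a constant tensor that vanishes on one maximal cell vanishes on all of them.

\subsection{A balanced graph}
We will use the following elementary fact. If finitely many vectors $v_i$ lie in no closed half-space, then they satisfy a linear relation with positive coefficients. Indeed, they generate the whole space as a cone, and this cone contains $-\sum v_i$. Note also that the hypothesis survives small perturbations of the $v_i$.

\begin{lm}\label{lm:graph}
There is a spanning balanced graph $h:\Gamma\to B_0$ such that every parallel section of $h^*\bigwedge^2TB_0$ comes from a constant bivector on $B$. If $B$ is compact, $\Gamma$ has no rays.
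\end{lm}

\begin{proof}
For each maximal cell $\sigma$, choose an interior point $c_\sigma$ and a finite set $D_\sigma$ of non-zero generators of the recession cone. Thus $D_\sigma=\emptyset$ if $\sigma$ is bounded. Fix a small $\epsilon>0$, and for each vertex $w$ of $\sigma$ put
\[
w_\sigma=(1-\epsilon)w+\epsilon c_\sigma.
\]
The graph $\Gamma$ has one vertex for each vertex of $B$, one for each $c_\sigma$, and one for each expression $w_\sigma+d$ with $d\in D_\sigma\cup\{0\}$. For each $\sigma$ it has the following edges, where $v$ and $w$ range over the vertices of $\sigma$.
\begin{enumerate}
\item From $c_\sigma$, a segment to each $w$ and a ray in each direction $d\in D_\sigma$.
\item From $w_\sigma$, a segment to $w$ and a segment to $c_\sigma$.
\item From $w_\sigma+d$ with $d\in D_\sigma$, a segment to $w_\sigma$ and a ray in the direction $d$.
\item From $v$, a segment to each $w_\sigma+d$ with $d\in D_\sigma\cup\{0\}$.
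\end{enumerate}
Apart from the vertices of $B$, these edges lie in the interior of $\sigma$. So they are affine paths in $B_0$. Any two vertices of $\Gamma$ associated with $\sigma$, including the vertices of $\sigma$, are joined by a directed path. Since $B$ is connected, Definition~\ref{df:bal}\ref{it:conn} follows.

We check balancing. The velocities at $c_\sigma$ lie in no closed half-space, because $c_\sigma$ is interior to $\sigma$. In particular, $\Gamma$ is spanning. At $w_\sigma$ and at $w_\sigma+d$ there are two outgoing edges, with opposite directions. Finally, let $v$ be a vertex of $B$. As $\epsilon\to0$, the velocities of the edges that leave $v$ into $\sigma$ tend to the vectors $w+d-v$, which generate the tangent cone of $\sigma$ at $v$. In the chart at $v$ these cones cover $\R^n$. So, for $\epsilon$ small, the velocities at $v$ lie in no closed half-space.

The edges associated with $\sigma$, with the vertices of $B$ removed, form a connected subset of $\Gamma$ that maps to the interior of $\sigma$. On this subset a parallel section is given by a single bivector $s_\sigma\in\bigwedge^2T_\sigma$. The edge from $c_\sigma$ to $v$ shows that, in the chart at $v$, the bivector $s_\sigma$ is the value of the section at $v$. So the $s_\sigma$ form a constant bivector.
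\end{proof}

\subsection{Constant bivectors}
Let $\tau$ be a cell. The chart at a vertex $v$ of $\tau$ identifies the spaces $T_\sigma/T_\tau$ with each other as $\sigma$ ranges over the maximal cells containing $\tau$. Suppose these identifications are independent of $v$, and denote the resulting space by $N_\tau$. The cells containing $\tau$ form a complete fan in $N_\tau$. If $\rho\subset\tau$, then $N_\tau$ is a quotient of $N_\rho$, so $N_\tau^*\subset N_\rho^*$.

\begin{df}\label{df:pol}
We say $B$ is \textbf{polarized} if $N_\tau$ is defined as above for every cell $\tau$, and we are given convex polytopes $P_\tau\subset N_\tau^*$ with the following properties.
\begin{enumerate}
\item The outer normal fan of $P_\tau$ is the fan of cells containing $\tau$.
\item For $\rho\subset\tau$, the face of $P_\rho$ corresponding to $\tau$ is a translate of $P_\tau$.
\end{enumerate}
\end{df}

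The polytopes $P_\tau$ are the Newton polytopes of the local branches of a strictly convex multivalued piecewise linear function. They are the cells of the discrete Legendre transform of $B$, see~\cite{GSi}.

\begin{lm}\label{lm:faces}
Let $k\geq1$. A translation invariant $k$-form on a convex polytope of dimension at least $k$ that vanishes on all $k$-dimensional faces is zero.
\end{lm}

\begin{proof}
We use induction on the dimension $m$ of the polytope, the case $m=k$ being trivial. If $m>k$, the form vanishes on every facet by induction. Choose linear coordinates $x_1,\ldots,x_m$ each of which is constant on some facet. Then the coefficient of $dx_I$ vanishes as soon as $I$ omits an index. Since $k<m$, every $I$ does.
\end{proof}

\begin{pr}\label{pr:biv}
Suppose $B$ is compact, $n\geq3$ and $H^2(B;\R)=0$. If $n>3$, suppose $B$ is polarized. Then every constant bivector $s$ on $B$ is zero.
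\end{pr}

\begin{proof}
The orientation and the integral structure determine a constant volume form $\Theta$ on $B$. Define a constant $(n-2)$-form by $\nu=\Theta(s\wedge\,\cdot\,)$. It suffices to show that $\nu=0$. The restriction of $\nu$ to a cell is independent of the maximal cell from which we restrict. By Stokes' theorem on the $(n-1)$-cells, the assignment
\[
\tau\longmapsto\int_\tau\nu
\]
is a cellular cocycle of degree $n-2$. Poincar\'e duality gives $H^{n-2}(B;\R)=0$, so it is a coboundary.

Suppose first that $n=3$. Then there is a function $f$ on the vertices of $B$ whose increment along each edge is the integral of $\nu$. It extends to a continuous function on $B$ that is affine on each cell with differential $\nu$. This function attains its maximum at a vertex, and it is affine in the chart at that vertex. So $\nu=0$.

Suppose now that $B$ is polarized. For each cell $\tau$, the bivector $s$ projects to a well defined element $s_\tau\in\bigwedge^2N_\tau$, which we view as a translation invariant $2$-form on $N_\tau^*$. Given an orientation of $\tau$, orient $N_\tau$ so that $N_\tau\oplus T_\tau$ has the orientation of $B$, and give $P_\tau$ the dual orientation. Consider the cellular chain
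\[
z=\sum_{\dim\tau=n-2}\Big(\int_{P_\tau}s_\tau\Big)\,[\tau].
\]
Each summand is independent of the orientation chosen for $\tau$.

We claim $z$ is a cycle. Let $\rho$ be an oriented $(n-3)$-cell. Orient each $(n-2)$-cell $\tau\supset\rho$ by a vector pointing from $\rho$ into $\tau$, followed by an oriented basis of $T_\rho$. Then $[\rho]$ has coefficient $-1$ in each $\partial[\tau]$. The image of this vector in $N_\rho$ is an outer conormal of the facet $P_\tau$ of the three dimensional polytope $P_\rho$. So each $P_\tau$ carries the boundary orientation. The form $s_\rho$ restricts to $s_\tau$ on $P_\tau$. Hence the coefficient of $[\rho]$ in $\partial z$ is
\[
-\sum_{\tau\supset\rho}\int_{P_\tau}s_\tau=-\int_{\partial P_\rho}s_\rho=0.
\]

A coboundary vanishes on a cycle, so
\begin{equation}\label{eq:pair}
\sum_{\dim\tau=n-2}\int_{P_\tau}s_\tau\int_\tau\nu=0.
\end{equation}
For each $\tau$, write $s_\tau=\lambda_\tau\,e_1\wedge e_2$ with $e_1,e_2$ an oriented basis of $N_\tau$. By the choice of orientations, both integrals in the corresponding term of~\eqref{eq:pair} are positive multiples of $\lambda_\tau$. Therefore all $\lambda_\tau$ vanish, and $\nu$ vanishes on every $(n-2)$-cell. Lemma~\ref{lm:faces} gives $\nu=0$.
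\end{proof}

\section{Hessian metrics}\label{sec:hess}
The proof of the following proposition uses the classical logarithmic estimate for positive superharmonic functions. Compare~\cite{CY}.

\begin{pr}\label{pr:liou}
Let $U$ be a connected integral affine manifold with a Hessian metric $g$. Suppose the metric completion $U\sqcup\Delta$ is compact and~\eqref{eq:codim} holds. Then every positive locally concave function $f$ on $U$ is constant.
\end{pr}

\begin{proof}
In integral affine coordinates, put $a^{ij}=\det(g)\,g^{ij}$. This is the cofactor matrix of a Hessian, so $\sum_j\partial_ja^{ij}=0$. Let $\eta\geq0$ be Lipschitz with compact support in the chart. If $f$ is smooth, then
\[
\int g(df,d\eta)\,d\mu=\int\sum_{i,j}a^{ij}\,\partial_if\,\partial_j\eta\,dx=-\int\eta\sum_{i,j}a^{ij}\,\partial_i\partial_jf\,dx\geq0.
\]
A general concave $f$ is locally Lipschitz, and its mollifications in the chart are concave. Passing to the limit and using a partition of unity, we obtain
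\begin{equation}\label{eq:super}
\int_Ug(df,d\eta)\,d\mu\geq0
\end{equation}
for every compactly supported Lipschitz $\eta\geq0$.

Let $\chi$ be Lipschitz with compact support. Taking $\eta=\chi^2/f$ in~\eqref{eq:super} gives
\[
\int\chi^2|d\log f|^2\,d\mu\leq2\int\chi\,g(d\log f,d\chi)\,d\mu.
\]
So, by the Cauchy-Schwarz inequality,
\begin{equation}\label{eq:log}
\int\chi^2|d\log f|^2\,d\mu\leq4\int|d\chi|^2\,d\mu.
\end{equation}

If $\Delta=\emptyset$, take $\chi=1$. Otherwise, put $r=d(\cdot,\Delta)$. The sets $\{r\geq\delta\}$ are compact subsets of $U$ for $\delta>0$. For a large integer $N$, let $\chi_N$ be the function of $r$ that is $0$ for $r\leq2^{-2N}$, is $1$ for $r\geq2^{-N}$, and increases linearly by $1/N$ on each interval $[2^{-j-1},2^{-j}]$ with $N\leq j<2N$. Since $|dr|\leq1$, assumption~\eqref{eq:codim} gives
\[
\int|d\chi_N|^2\,d\mu\leq\sum_{j=N}^{2N-1}\frac{4^{j+1}}{N^2}\,C\,4^{-j}=\frac{4C}{N}.
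\]
Letting $N\to\infty$ in~\eqref{eq:log}, we find that $df=0$ almost everywhere.
\end{proof}

\section{Applications}\label{sec:app}

\begin{proof}[\textbf{Proof of Theorems~\ref{tm:cpt} and~\ref{tm:exact}}]
Let $h$ be the graph of Lemma~\ref{lm:graph} and put $K=h(\Gamma)$. Then $h$ is a spanning balanced graph in any neighborhood of $K$. In the setting of Theorem~\ref{tm:cpt}, Lemma~\ref{lm:graph} and Proposition~\ref{pr:biv} verify assumption~\ref{it:A} of Theorem~\ref{tm:gen}. In the setting of Theorem~\ref{tm:exact}, assumption~\ref{it:B} holds.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{tm:hess}}]
Suppose $E$ is finite. By Propositions~\ref{pr:loc} and~\ref{pr:liou}, it is constant. Proposition~\ref{pr:loc}\ref{it:E} then shows that $\partial\beta=0$ for every leading class of every fiber. By parts~\ref{it:S} and~\ref{it:o} of the same proposition, $S$ and the classes $o_\beta$ are locally constant on $U$. A leading class $\beta$ comes from $H_2(M;\Z)$, so it is fixed by monodromy. Thus $o_\beta$ is a non-zero parallel section of $\bigwedge^2TU$, contrary to assumption.
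\end{proof}

For Corollary~\ref{cy:formal} we use the Hochschild-Kostant-Rosenberg theorem in the following form, see~\cite{Se}. Let $V$ be a finite dimensional vector space placed in degree one. Send a Hochschild cochain $\gamma=(\gamma_k)_{k\geq0}$ of the exterior algebra $\bigwedge V$ to the formal function
\[
b\longmapsto\sum_k\gamma_k(b,\ldots,b),\qquad b\in V.
\]
This induces an isomorphism from the Hochschild cohomology of $\bigwedge V$ to $\prod_k\Sym^k(V^*)\otimes\bigwedge V$.

\begin{proof}[\textbf{Proof of Corollary~\ref{cy:formal}}]
By Lemma~\ref{lm:iso}, $L$ is strongly unobstructed. So, the divisor axiom gives
\begin{equation}\label{eq:mc}
\m_k(b,\ldots,b)=0,\qquad k\geq0,\quad b\in V=H^1(L;\R).
\end{equation}
Property~\eqref{eq:mc} is preserved by any $A_\infty$ isomorphism $\f$ with $\f_0=0$. Indeed, such an isomorphism takes solutions of the Maurer-Cartan equation to solutions by way of the map $b\mapsto\sum_k\f_k(b,\ldots,b)$, and this map is a formal automorphism of $V\otimes\Lambda_0$.

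The de Rham algebra of a torus is formal. So, after applying an isomorphism with real coefficients, we may assume that $\m$ agrees modulo $\Lambda_+$ with the $A_\infty$ structure $\overline\m$ given by the cup product on $\bigwedge V$. Let $0<\lambda_1<\lambda_2<\cdots$ be the positive elements of $\omega(G(J))$. Suppose inductively that
\[
\m=\overline\m+T^{\lambda_i}\gamma+(\text{terms of order }\lambda_j\text{ with }j>i).
\]
The $A_\infty$ relations say that $\gamma$ is a Hochschild cocycle of degree two. By~\eqref{eq:mc} and the Hochschild-Kostant-Rosenberg theorem, it is the coboundary of a cochain $\xi$ of degree one. Since $\bigwedge V$ is graded commutative, cochains with no inputs are closed, so we may take $\xi_0=0$. Transporting $\m$ by the isomorphism $\id\pm T^{\lambda_i}\xi$, with the appropriate sign, removes the term $\gamma$. It preserves~\eqref{eq:mc}, and all exponents remain in the monoid $\omega(G(J))$. Since this monoid is discrete, the composition of these isomorphisms converges $T$-adically to an isomorphism from $\m$ to $\overline\m$.

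Finally, every element of $H^1(L;\Lambda_+)$ is a bounding cochain for $\overline\m$. The deformed differential is the graded commutator with that element, which is zero. The statement about Floer cohomology follows.
\end{proof}

\end{document}
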